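# Mapping tori of coherent hyperbolic groups are coherent, but not effectively so

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $G$ act on a tree with finite edge stabilizers of bounded order, and let $\Phi$ be an injective endomorphism of $G$ carrying vertex stabilizers into vertex stabilizers. We show that the mapping torus of $\Phi$ is coherent exactly when the vertex stabilizers and their induced mapping tori are. It follows that every ascending HNN-extension of a coherent hyperbolic group is coherent, which proves a conjecture of Wise. We also show that the Feighn–Handel theorem has no effective version. There are one-relator free-by-cyclic groups, some of them hyperbolic, in which neither presentations of subgroups nor membership in subgroups can be determined algorithmically.

## 1. Introduction

*Coherence* of a group means that, for its subgroups, finite generation implies finite presentability. Scott [Sco73] established this property for 3-manifold groups, and Jaikin-Zapirain and Linton [JL25] established it for one-relator groups. An injective endomorphism $\Phi$ of a group $G$ has a *mapping torus*
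$$M(\Phi)=\langle G,t\mid txt^{-1}=\Phi(x),\ x\in G\rangle ,$$
and Feighn and Handel [FH99] proved that $M(\Phi)$ is coherent when $G$ is free, of any rank.

Wise conjectured that $G\rtimes\mathbb Z$ is coherent for every coherent hyperbolic group $G$ [Wis20, Conjecture 7.4]. Jaikin-Zapirain, Linton and Sánchez-Peralta [JLS25] proved this when $G$ is one-ended. They also proved it when $G\rtimes \mathbb Z$ satisfies the weak Atiyah conjecture, using $L^2$-Betti numbers to reduce to the one-ended factors. We carry out such a reduction with no analytic hypothesis, no finiteness assumption on $G$, and no surjectivity assumption on $\Phi$.

Suppose that $G$ acts on a tree. The *peripheral subgroups* of $M(\Phi)$ are the vertex stabilizers $G_v$, together with the groups $\langle G_v,s\rangle$ where $s=gt^k$, $g\in G$, $k\ge1$ and $sG_vs^{-1}\le G_v$. A group of the second kind is a mapping torus of $G_v$.

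THEOREM 1.1 (Main Theorem). *Let $G$ act on a tree with finite edge stabilizers of bounded order. Let $\Phi$ be an injective endomorphism of $G$ that maps each vertex stabilizer into a vertex stabilizer. Then $M(\Phi)$ is coherent if and only if its peripheral subgroups are coherent.*

For a free action this is [FH99, Theorem 1.1]. When $G$ is finitely generated, no condition on $\Phi$ beyond injectivity is needed.

COROLLARY 1.2. *Let $\Phi$ be an injective endomorphism of a finitely generated coherent group $G$, and let $G$ act on a Stallings–Dunwoody tree. Then $M(\Phi)$ is coherent if and only if the peripheral subgroups $\langle G_v,s\rangle$ with $G_v$ one-ended are coherent.*

COROLLARY 1.3. *The mapping torus of any injective endomorphism of a coherent hyperbolic group is coherent. In particular, Wise's conjecture holds.*

The edge stabilizers in Theorem 1.1 cannot be allowed to be finite of unbounded order. The group $\bigoplus_{n\ge0}\mathbb Z/2$ acts on a tree with all stabilizers finite, and the mapping torus of the shift is the incoherent group $\mathbb Z/2\wr\mathbb Z$. Nor can they be allowed to be infinite cyclic. Let $\mathbb Z[1/2]\rtimes_2\mathbb Z$ act on its Bass–Serre tree, and let $\Phi$ multiply $\mathbb Z[1/2]$ by $3$. The peripheral subgroups are cyclic or solvable Baumslag–Solitar groups, so they are coherent. But $M(\Phi)$ contains $\mathbb Z[1/6]\rtimes_{2/3}\mathbb Z$, which is finitely generated and not finitely presented [BS78].

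The other natural strengthening of the Feighn–Handel theorem is algorithmic. A group is *effectively coherent* if some algorithm computes, from a finite subset, a finite presentation of the subgroup it generates. Linton [Lin25] records as open whether mapping tori of finitely generated free groups are effectively coherent, and whether they have decidable membership problem. Both answers are negative. For $n\ge1$ put
$$\Gamma_n=\langle t,u,w,c\mid tut^2u^2\cdots t^nu^n=utu^2t^2\cdots u^nt^n,\ \ w^{-1}tw=u,\ \ c^{-1}tc=w\rangle .$$
Eliminating $u$ and $w$ shows that $\Gamma_n$ is a one-relator group.

THEOREM 1.4. *Each $\Gamma_n$ is the mapping torus of an automorphism of a finitely generated free group. For $n=1$ the automorphism is $a\mapsto a$, $b\mapsto ba$, $c\mapsto cb$, and for $n\ge9$ the group $\Gamma_n$ is hyperbolic. Moreover, for every $n$:*

(1) *$\Gamma_n$ has a finitely generated free subgroup with undecidable membership problem.*

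(2) *No algorithm, given a finite subset of $\Gamma_n$ that generates a free group, computes the rank of that group. In particular, $\Gamma_n$ is not effectively coherent.*

The group $\Gamma_1$ is a hydra group of Dison and Riley [DR13]. Rank three is the least possible in (1): in smaller rank the mapping torus of an automorphism is a 3-manifold group, and its membership problem is decidable [FW16]. Item (1) also answers the subgroup membership problem for one-relator groups, which to our knowledge was open. Gray [Gra20] had shown that submonoid membership can be undecidable in such groups. Our automorphisms are reducible, and we do not settle the fully irreducible case.

The proof of Theorem 1.1 (§§2–6) rests on two ideas from [FH99]. One is to minimize a relative rank. The other is to apply $\Phi$ to any relation that appears during Stallings folding [Sta83]. We add a closure operation that absorbs the vertex stabilizers, and a weight under which folding behaves well in the presence of torsion.

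The closest precedent for Theorem 1.4 (§7) is Kazachkov's proof [Kaz26] that membership is undecidable in incoherent right-angled Artin groups. Following Conway [Con72], he encodes a counter machine by arithmetic progressions. He obtains an undecidable product of two subgroups and then passes to a centralizer extension. Our argument has the same outline. To remain among free-by-cyclic groups, however, the second subgroup must be cyclic. We achieve this by walking around the tree of configurations, a device from reversible computation [LMT00].

## 2. Preliminaries

All actions on trees are without inversions. Through §6, $G$ acts on a tree $T$ whose edge stabilizers have order at most $C$, and $\Phi$ is as in Theorem 1.1. We write $M=M(\Phi)$, and $p:M\to\mathbb Z$ is the homomorphism with $p(G)=0$ and $p(t)=1$.

A group is *small* if it has order at most $C$, and *big* otherwise. A small subgroup of $G$ fixes a vertex of $T$. A big subgroup fixes at most one vertex, and such a vertex lies in every subtree that the subgroup preserves.

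LEMMA 2.1.

(1) *Each element of $M$ equals $t^{-q}xt^r$ for some $q,r\ge0$ and $x\in G$.*

(2) *If $G'\le G$, $s=gt^k$ with $g\in G$ and $k\ge1$, and $sG's^{-1}\le G'$, then $\langle G',s\rangle$ is the mapping torus of the endomorphism of $G'$ induced by $s$.*

(3) *A group acting on a tree with coherent vertex stabilizers and virtually polycyclic edge stabilizers is coherent.*

*Proof.* Item (1) follows from the relations. For (2), if $s^{-q}xs^r=1$ with $x\in G'$, then applying $p$ gives $q=r$, so $x=1$. Item (3) goes back to Karrass and Solitar [KS70]. A finitely generated subgroup acts cocompactly on a subtree with finitely generated edge stabilizers. Its vertex stabilizers are therefore finitely generated, hence finitely presented. □

Sections 3–6 are devoted to the following special case of the Main Theorem.

PROPOSITION 2.2 (Main Proposition). *Suppose that $G$ is generated by $\bigcup_{n\ge0}\Phi^n(A)$ for a finite set $A$. If the peripheral subgroups of $M$ are coherent, then $M$ is finitely presented.*

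*Proof of Theorem 1.1 assuming Proposition 2.2.* Coherence passes to subgroups, so only sufficiency needs proof. Let $H\le M$ be finitely generated. If $p(H)=0$, then $H$ is conjugate into $G$, which is coherent by Lemma 2.1(3).

Otherwise $p(H)=m\mathbb Z$ with $m>0$, and after conjugation $H$ contains an element $s=gt^m$ with $g\in G$. Then $H$ is generated by $s$ and finitely many elements of $\ker p$. Conjugating these by a high power of $s$ gives $H=\langle s,A\rangle$ with $A\subset G$ finite. Let $G'=\langle s^nAs^{-n}:n\ge0\rangle$, and let $\Psi$ be the endomorphism of $G'$ induced by $s$. Then $H\cong M(\Psi)$, and the action of $G'$ on $T$ satisfies the hypotheses of Theorem 1.1 for $\Psi$.

It remains to check that the peripheral subgroups of $M(\Psi)$ are coherent. This is clear for $G'_v\le G_v$. A peripheral subgroup $\langle G'_v,s'\rangle$ with $G'_v$ small is virtually cyclic. If $G'_v$ is big, then $s'G_vs'^{-1}$ fixes a vertex and contains a big subgroup of $G_v$, so it fixes $v$. Thus $\langle G'_v,s'\rangle$ lies in the peripheral subgroup $\langle G_v,s'\rangle$ of $M$. Proposition 2.2 now applies to $\Psi$. □

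*Proof of Corollary 1.2.* Since $G$ is finitely presented, it acts cocompactly on a tree with finite edge stabilizers and with finite or one-ended vertex stabilizers [Dun85]. This is what we mean by a Stallings–Dunwoody tree. Finite groups and finitely generated one-ended groups fix a vertex in any action with finite edge stabilizers, so Theorem 1.1 applies to $\Phi$. The peripheral subgroups not listed in the corollary are subgroups of $G$ or are virtually cyclic. □

*Proof of Corollary 1.3.* A one-ended vertex stabilizer $V=G_v$ is quasiconvex, so it is hyperbolic and coherent. Injective endomorphisms of one-ended hyperbolic groups are surjective, by Sela [Sel97] in the torsion-free case and Moioli [Moi13] in general. Hence the peripheral subgroups in Corollary 1.2 have the form $V\rtimes\mathbb Z$. By [JLS25, Proposition 6.7], $V\rtimes\mathbb Z$ is coherent for every coherent one-ended hyperbolic group $V$.

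We recall why this last statement needs no further hypothesis. If $V$ is virtually a surface group, then $V\rtimes\mathbb Z$ is virtually a 3-manifold group. Otherwise $V\rtimes\mathbb Z$ acts on the canonical JSJ tree of $V$ [Bow98], with virtually polycyclic edge stabilizers and with vertex stabilizers $V_x\rtimes\mathbb Z$. If $V_x$ is virtually free, then $V_x\rtimes\mathbb Z$ is coherent by Theorem 1.1. If not, $V_x$ is rigid, the monodromy has finite order in $\mathrm{Out}(V_x)$ (see [Lev05]), and $V_x\rtimes\mathbb Z$ is virtually the coherent group $V_x\times\mathbb Z$. Lemma 2.1(3) completes the argument. □

## 3. Closed subgroups and trees

The vertex stabilizers need not be finitely generated, so we treat each big one as an indivisible unit.

*Definition* 3.1. A subgroup $Y\le G$ is *closed* if $G_v\le Y$ whenever $Y\cap G_v$ is big. Intersections of closed subgroups are closed, so every subset $\Sigma\subset G$ lies in a least closed subgroup $\mathrm{cl}(\Sigma)$. A closed subgroup is *finitary* if it is the closure of a finite set.

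A big vertex stabilizer is finitary, being the closure of any $C+1$ of its elements. If $Y$ is closed, then so is $\Phi^{-1}(Y)$, because $\Phi$ is injective and maps vertex stabilizers into vertex stabilizers.

LEMMA 3.2. *Let $S\subset T$ be a subtree, and suppose that $gS\cap S\ne\emptyset$ for all $g\in\Sigma$. If $Y=\mathrm{cl}(\Sigma)$, then $YS$ is a subtree.*

*Proof.* Let $Y_1$ be generated by all $g\in Y$ with $gS\cap S\neq\emptyset$. Then $Y_1S$ is a subtree and $\Sigma\subset Y_1$, so it suffices to show that $Y_1$ is closed. If $Y_1\cap G_v$ is big, then $v\in Y_1S$, and after translating by $Y_1$ we may assume that $v\in S$. Since $Y$ is closed, $G_v\le Y$. By the definition of $Y_1$, it follows that $G_v\le Y_1$. □

Taking $S$ to be a large finite subtree, we see that a finitary subgroup acts cocompactly on some subtree of $T$.

*Notation* 3.3. Put $\mu(D)=1/|D|$ for a small group $D$, and $\mu(D)=1/(2C)$ for a big one. Then $\mu$ is positive, it does not increase on passing to an overgroup, and
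$$\mu(D')\le\tfrac12\mu(D)\quad\text{if $D$ is small and $D\lneq D'$.}\tag{3.1}$$
For a closed subgroup $Y$ acting cocompactly on a subtree $S$, let $\mu(Y,S)$ be the sum of $\mu(Y_z)$ over representatives $z$ of the $Y$-orbits of vertices and edges of $S$. The *complexity* $\kappa(Y)$ is the least such sum. It exists because all values of $\mu$ are multiples of $1/(2C)!$.

LEMMA 3.4. *Let $X$ be finitary, with $\kappa(X)=\mu(X,S)$. Suppose that $gS\cap S\ne\emptyset$ for all $g\in\Sigma$, and let $Y=\mathrm{cl}(X\cup\Sigma)$. Then $Y=X$ or $\kappa(Y)<\kappa(X)$.*

*Proof.* By Lemma 3.2, $YS$ is a subtree. The map $X\backslash S\to Y\backslash YS$ is onto and $\mu(Y_z)\le\mu(X_z)$, so $\kappa(Y)\le\mu(Y,YS)\le\kappa(X)$. Suppose that equality holds. Then the map is bijective, and $\mu(Y_z)=\mu(X_z)$ for each vertex $z$ of $S$. This forces $Y_z=X_z$: use (3.1) if $X_z$ is small, and $X_z=G_z$ if it is big.

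Given $g\in\Sigma$, choose a vertex $z\in S$ with $gz\in S$. By bijectivity, $gz=xz$ for some $x\in X$. Hence $g\in xY_z\subset X$. □

## 4. Extensions and chains

*Definition* 4.1. An *extension* $\alpha$ of a finitary subgroup $X$ consists of a finite connected graph of groups with a base vertex, and a homomorphism $\rho$ from its fundamental group $\Pi$ to $G$, such that:

- the edge groups are small;
- the base vertex group is $X$, and $\rho$ is the inclusion on it;
- $\rho$ maps each other vertex group isomorphically onto a small subgroup of $G$ or onto a big vertex stabilizer.

The *target* of $\alpha$ is the finitary subgroup $X^\alpha=\mathrm{cl}(\rho\Pi)$. Its *weight* is
$$\mathrm{wt}(\alpha)=\sum_{\text{edges }e}\mu(\Pi_e)-\sum_{\text{nonbase vertices }x}\mu(\Pi_x).$$
The weight is nonnegative, as one sees by pairing each nonbase vertex with the edge of a maximal tree that leads from it toward the base.

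The extension is *exact* if $\rho$ is injective and every big subgroup of $\Pi$ whose image fixes a vertex of $T$ is conjugate into a vertex group of $\alpha$.

If $\alpha$ is exact, then $\rho\Pi$ is closed. Indeed, a big intersection $\rho\Pi\cap G_v$ lies in a conjugate of the image of a big vertex group, and these images are closed. So in this case $\rho:\Pi\to X^\alpha$ is an isomorphism.

We need three operations on extensions.

*Splitting.* A connected subgraph containing the base vertex defines an extension $\beta$ of $X$. Collapse this subgraph, and replace the resulting vertex group by $X^\beta$. The incident edge groups still inject, so we obtain an extension $\gamma$ of $X^\beta$. It has target $X^\alpha$, and $\mathrm{wt}(\alpha)=\mathrm{wt}(\beta)+\mathrm{wt}(\gamma)$.

*Merging.* Conversely, let $\beta$ be an exact extension of $X$, and let $\gamma$ be an extension of $X^\beta$. The edge groups of $\gamma$ at its base vertex are finite, so they are conjugate into vertex groups of $\beta$. We may therefore blow up that vertex to the graph of groups of $\beta$. This gives an extension $\alpha$ that splits into $\beta$ and $\gamma$.

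*Transport.* Let $\alpha$ be an extension of $X$, and let $Y$ be finitary with $\Phi(X)\le Y$. Replace $\rho$ by $\Phi\rho$. Enlarge the base vertex group from $\Phi(X)$ to $Y$, and enlarge each big nonbase vertex group from $\Phi(G_v)$ to the vertex stabilizer that contains it. Leave the edge groups unchanged. The result is an extension $\Phi\alpha$ of $Y$ with the same weight as $\alpha$. Its fundamental group is obtained from $\Pi$ by amalgamating the enlarged groups along the old ones.

LEMMA 4.2.

(1) *Suppose that $\alpha$ splits into $\beta$ and $\gamma$, and that $\beta$ is exact. Then $\alpha$ is exact if and only if $\gamma$ is.*

(2) $\Phi(X^\alpha)\le Y^{\Phi\alpha}$.

(3) *If $\Phi\alpha$ is exact, then so is $\alpha$.*

*Proof.* In (1), $\alpha$ and $\gamma$ have the same $\Pi$ and $\rho$, and vertex groups of $\alpha$ lie in vertex groups of $\gamma$. So exactness of $\alpha$ implies that of $\gamma$. For the converse, apply the exactness of $\beta$ to those big subgroups that are conjugate into the base group of $\gamma$.

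Item (2) holds because $\Phi^{-1}(Y^{\Phi\alpha})$ is closed and contains $\rho\Pi$.

For (3), the edge groups are unchanged, so reduced words remain reduced. Thus $\Pi$ embeds in the fundamental group of $\Phi\alpha$, and the Bass–Serre tree $\Theta$ of $\alpha$ embeds equivariantly in the tree $\Theta'$ of $\Phi\alpha$. It follows that $\Phi\rho$, and hence $\rho$, is injective. If $D\le\Pi$ is big and $\rho(D)$ fixes a vertex of $T$, then so does $\Phi\rho(D)$. Hence $D$ fixes a vertex of $\Theta'$, and therefore a vertex of the invariant subtree $\Theta$. □

From now on, $A$ is as in the Main Proposition.

*Definition* 4.3. A *chain* is a sequence $(\alpha_1,\dots,\alpha_k)$, $k\ge1$, in which $\alpha_i$ is an extension of $X_{i-1}$ with target $X_i$, and
$$A\subset X_0,\qquad \Phi(X_0)\le X_k .$$
Its weight is $\sum\mathrm{wt}(\alpha_i)$. A chain is *minimal* if no chain has smaller weight.

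Chains exist: take $X_0=\mathrm{cl}(A)$, and attach one loop with trivial edge group for each element of $\Phi(A)$. Weights are nonnegative multiples of $1/(2C)!$, so minimal chains exist as well.

*Remark* 4.4. If $(\alpha_1,\dots,\alpha_k)$ is a chain, then so is its *shift* $(\alpha_2,\dots,\alpha_k,\Phi\alpha_1)$, where $\Phi\alpha_1$ is regarded as an extension of $X_k$. This follows from Lemma 4.2(2). The shift starts at $X_1$ and has the same weight.

For a free action with $C=1$, a chain of length one corresponds to an invariant labeled graph pair of [FH99], and its weight is the relative rank.

## 5. Minimizing weight

PROPOSITION 5.1. *Every term of a minimal chain is exact.*

*Proof.* We use induction on the pair $(\kappa(X_0),k)$, ordered lexicographically. It suffices to show that $\alpha=\alpha_1$ is exact. For then, if $k>1$, merging $\alpha_1$ with $\alpha_2$ gives a shorter minimal chain starting at $X_0$, and induction together with Lemma 4.2(1) accounts for the other terms.

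Write $X=X_0$, and choose a subtree $S$ with $\mu(X,S)=\kappa(X)$.

*Step* 1 (Models). Call an extension of $X$ *equivalent* to $\alpha$ if it has the same $\Pi$ and $\rho$, the same weight, and the same big vertex stabilizers in its Bass–Serre tree. Equivalent extensions have the same target, and one is exact if and only if the other is.

A *model* is a cocompact $\Pi$-tree $\Lambda$, together with a $\rho$-equivariant map $\phi:\Lambda\to T$, such that:

- $\Lambda$ contains the $X$-tree $S$, and $gS\cap S=\emptyset$ for $g\in\Pi\setminus X$;
- collapsing each translate of $S$ gives the tree of an extension equivalent to $\alpha$;
- $\phi$ is the inclusion on $S$, sends vertices to vertices, and sends each edge to an edge or a vertex.

To construct a model, blow up the base vertex to $S$, which is possible because the edge groups are finite. Send each vertex $x$ outside $\Pi S$ to a vertex fixed by $\rho(\Pi_x)$, equivariantly. Then map edges to geodesics and subdivide. Subdivision does not change the weight.

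Call an edge *flat* if $\phi$ sends it to a vertex. Choose a model that minimizes the sum of $\mu(\Pi_e)$ over the orbits of edges that are not flat. Subject to this, minimize the number of edge orbits. Replace $\alpha$ by the equivalent extension that this model defines.

*Step* 2 (The case of a flat edge). Suppose that $e$ is flat, with endpoints $y_1,y_2$ and image $v$. If some $y_i$ lies outside $\Pi S$, is not in the orbit of the other endpoint, and has $\Pi_{y_i}=\Pi_e$, then collapsing the orbit of $e$ gives a model with fewer edge orbits. So this does not happen.

Suppose first that neither endpoint lies in $\Pi S$. Collapse $e$ in the graph of groups of $\alpha$. The image $D$ of the new vertex group fixes $v$. Replace that vertex group by $D$ if $D$ is small, and by $G_v$ if $D$ is big. The result is an extension of $X$ with the same target. The weight has dropped by
$$\mu(\Pi_e)-\mu(\Pi_{y_1})+\mu(D)\qquad\text{or}\qquad \mu(\Pi_e)-\mu(\Pi_{y_1})-\mu(\Pi_{y_2})+\mu(D),$$
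according as the endpoints are in one orbit or in two. Both quantities are at least $\mu(D)>0$, the second by (3.1). This contradicts the minimality of the chain.

We may therefore assume that $y_1\in S$. Split $\alpha$ into $\beta$ and $\gamma$, where $\beta$ consists of the base vertex and the edge $e$. There are two possibilities.

- If $y_2\notin\Pi S$, then $\mathrm{wt}(\beta)=\mu(\Pi_e)-\mu(\Pi_{y_2})>0$. Put $\Sigma=\rho(\Pi_{y_2})$, which fixes $v\in S$.
- If $y_2\in gS$, then $\mathrm{wt}(\beta)=\mu(\Pi_e)>0$. Put $\Sigma=\{\rho(g)\}$, and note that $v\in S\cap\rho(g)S$.

In both cases $X^\beta=\mathrm{cl}(X\cup\Sigma)$, and Lemma 3.4 applies. If $X^\beta=X$, then $(\gamma,\alpha_2,\dots,\alpha_k)$ is a chain of smaller weight, which is impossible. Hence $\kappa(X^\beta)<\kappa(X)$.

The shift $(\gamma,\alpha_2,\dots,\alpha_k,\Phi\beta)$ of $(\beta,\gamma,\alpha_2,\dots,\alpha_k)$ is a minimal chain starting at $X^\beta$. By induction, $\gamma$ and $\Phi\beta$ are exact. Lemma 4.2(3) shows that $\beta$ is exact, and Lemma 4.2(1) then shows that $\alpha$ is exact.

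In the remaining steps we assume that there are no flat edges.

*Step* 3 (Edge stabilizers are as large as possible). Let $e$ be an edge with endpoints $x$ and $y$, and put $D=\Pi_x\cap\rho^{-1}(G_{\phi(e)})$. We claim that $D=\Pi_e$. This is clear if $e\subset\Pi S$.

Otherwise, suppose that $\Pi_e\lneq D$. The group $D$ is small, since $\rho$ is injective on $\Pi_x$. In the quotient graph of groups, replace $e$ by two edges: an edge $[x,y']$ with group $D$ and an edge $[y',y]$ with group $\Pi_e$, where the new vertex $y'$ has group $D$. This changes neither $\Pi$ nor the weight. Because $\rho(D)$ fixes $\phi(y)$, we may set $\phi(y')=\phi(y)$. In the resulting model $[y',y]$ is flat, and $\mu(D)<\mu(\Pi_e)$. This contradicts the choice of model.

*Step* 4 (There are no folds). Suppose that distinct edges $e_1=[x,y_1]$ and $e_2=[x,y_2]$ have the same image. By Step 3, $\Pi_{e_1}=\Pi_{e_2}$.

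The two edges lie in different orbits. Indeed, if $ge_1=e_2$, then $\rho(g)$ fixes $\phi(e_1)$ pointwise, so $gx=x$. Step 3 then gives $g\in\Pi_{e_1}$, a contradiction. Also, $\phi$ is injective on each translate of $S$, so we may assume that $e_2\not\subset\Pi S$.

Slide $e_2$ across $e_1$, equivariantly, so that it joins $y_1$ to $y_2$. All stabilizers are unchanged, and $e_2$ has become flat. This again contradicts the choice of model.

*Step* 5 (Exactness). We have shown that $\phi$ is locally injective, so it embeds $\Lambda$ in $T$. An element of $\ker\rho$ therefore fixes every vertex of $\Lambda$. It is trivial, since $\rho$ is injective on vertex stabilizers. A subgroup of $\Pi$ whose image fixes a vertex of $T$ also fixes the nearest vertex of $\phi(\Lambda)$, so it is conjugate into a vertex group of $\alpha$. Thus $\alpha$ is exact. □

## 6. Conclusion of the proof

*Proof of the Main Proposition.* We exhibit $M$ as a retract of a finitely presented group.

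Let $\mathcal V$ be the set of vertices of $T$ with big stabilizer. For $v\in\mathcal V$, let $f(v)\in\mathcal V$ be the unique vertex fixed by $\Phi(G_v)$. Then $f(gv)=\Phi(g)f(v)$ for $g\in G$.

*Step* 1 (Exhausting $G$). By Proposition 5.1 and merging, there is a minimal chain with a single term. Denote it by $\alpha_0$; it is an extension of $X_0$ with target $X_1\ge\Phi(X_0)$. Repeated shifting gives extensions $\alpha_{n+1}=\Phi\alpha_n$ of $X_{n+1}$, with targets $X_{n+2}\geq\Phi(X_{n+1})$. Each $\alpha_n$ is a minimal chain, so it is exact. Since $\Phi^n(A)\subset X_n$, we have $G=\bigcup X_n$.

Let $G_u$, $u\in U$, be the big nonbase vertex groups of $\alpha_0$. Exactness and the description of transport give the following.

(a) $X_{n+2}$ is obtained from $\Phi(X_{n+1})$ by amalgamating $X_{n+1}$ along $\Phi(X_n)$, and amalgamating $G_{f^{n+1}(u)}$ along $\Phi(G_{f^n(u)})$ for each $u\in U$.

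The group $X_0$ acts cocompactly on a subtree. Let $G_v$, $v\in W_0$, be the big vertex groups of the quotient graph of groups, and put $W=W_0\cup U$. This set is finite, and the following hold.

(b) $X_0$ is generated by the $G_v$, $v\in W_0$, and finitely many other elements.

(c) $X_1$ has a presentation consisting of the groups $G_v$, $v\in W$, finitely many other generators, and finitely many other relations.

(d) For $v\in W_0$, there are $h\in X_1$ and $v'\in W$ with $f(v)=hv'$.

For (d), note that $\Phi(G_v)$ is a big subgroup of $X_1$ fixing $f(v)$, and use the exactness of $\alpha_0$.

*Step* 2 (Limits of vertex stabilizers). Let $\mathcal V_\infty$ be the quotient of $\mathcal V\times\mathbb N$ by $(v,n)\sim(f(v),n+1)$. The formulas
$$g(v,n)=(\Phi^n(g)v,n),\qquad t(v,n)=(f(v),n)$$
define an action of $M$ on $\mathcal V_\infty$. Write $\bar v$ for the class of $(v,0)$. Its stabilizer is
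$$P_v=\{t^{-q}xt^r:\ q,r\ge0,\ x\in G,\ xf^r(v)=f^q(v)\}.$$
In particular, $P_v\cap\ker p$ is the increasing union of the groups $t^{-q}G_{f^q(v)}t^q$.

We claim that $P_v$ is coherent. This is clear if $p(P_v)=0$. Suppose that $p(P_v)=k\mathbb Z$ with $k>0$. After conjugating by a power of $t$, which replaces $v$ by some $f^q(v)$, we may assume that $P_v$ contains $s=xt^k$ with $xf^k(v)=v$. Then $sG_vs^{-1}\le G_v$, and
$$s^{-j}G_vs^j=t^{-jk}G_{f^{jk}(v)}t^{jk}\qquad (j\ge0).$$
So $P_v=\langle G_v,s\rangle$ is peripheral, and the claim follows.

*Step* 3 (Imposing finitely many relations). Let $z_1,\dots,z_m$ represent the distinct $M$-orbits that meet $\{\bar v:v\in W\}$, and let $P_1,\dots,P_m$ be their stabilizers. Put
$$L=P_1*\cdots*P_m*F(A\cup\{t\}),$$
and let $\pi:L\to M$ be the natural surjection. For $v\in W$, choose $\ell_v\in L$ with $\pi(\ell_v)z_i=\bar v$ for the appropriate $i$. Define $\lambda_v:P_v\to L$ by
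$$\lambda_v(g)=\ell_v\,\big(\pi(\ell_v)^{-1}g\,\pi(\ell_v)\big)\,\ell_v^{-1},$$
where the middle term is read in the free factor $P_i$. Then $\pi\lambda_v$ is the inclusion.

We now pass to a quotient $\bar L$ of $L$ by finitely many relations that hold in $M$. By (c), finitely many such relations give a homomorphism $\sigma:X_1\to\bar L$ such that $\pi\sigma$ is the inclusion and $\sigma=\lambda_v$ on $G_v$ for each $v\in W$.

Let $v\in W_0$, with $h$ and $v'$ as in (d). Since $t\bar v=h\bar v'$, the points $\bar v$ and $\bar v'$ have the same representative $z_i$. Moreover $y=\pi(\ell_{v'})^{-1}h^{-1}t\,\pi(\ell_v)$ lies in $P_i$. Impose the single relation $t\ell_v=\sigma(h)\ell_{v'}y$. For every $g\in G_v$ it gives
$$t\sigma(g)t^{-1}=\sigma(h)\,\lambda_{v'}\big(h^{-1}\Phi(g)h\big)\,\sigma(h)^{-1}=\sigma(\Phi(g)).$$
By (b), finitely many more relations ensure that $t\sigma(g)t^{-1}=\sigma(\Phi(g))$ for all $g\in X_0$. This completes the definition of $\bar L$.

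*Step* 4 (Extending $\sigma$). Suppose that $\sigma$ is defined on $X_{n+1}$ and satisfies
$$\sigma(\Phi(g))=t\sigma(g)t^{-1}\quad(g\in X_n),\qquad \sigma(g)=t^n\lambda_u(t^{-n}gt^n)t^{-n}\quad(g\in G_{f^n(u)},\ u\in U).$$
Step 3 provides this for $n=0$. The same two formulas with $n+1$ in place of $n$ define homomorphisms on $\Phi(X_{n+1})$ and on the groups $G_{f^{n+1}(u)}$. The first of these agrees with $\sigma$ on $\Phi(X_n)$, and it agrees with the others on the groups $\Phi(G_{f^n(u)})$. By (a), they combine to extend $\sigma$ over $X_{n+2}$.

We obtain $\sigma:G\to\bar L$ with $\sigma(\Phi(g))=t\sigma(g)t^{-1}$ for all $g$. Setting $\sigma(t)=t$ gives a section $\sigma:M\to\bar L$ of $\pi$.

*Step* 5 (Finite presentation). Choose finitely generated subgroups $P_i'\le P_i$ so large that $L'=P_1'*\cdots*P_m'*F(A\cup\{t\})$ contains all the imposed relators and a preimage of each element of $\sigma(A\cup\{t\})$. Let $\bar L'$ be the quotient of $L'$ by those relators. By Step 2, $\bar L'$ is finitely presented.

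Each $P_i'$ embeds in $\bar L'$, because it embeds in $M$. So $\bar L$ is obtained from $\bar L'$ by amalgamating each $P_i$ along $P_i'$, and hence $\bar L'\le\bar L$. Since $\sigma(M)\le\bar L'$, the group $M$ is a retract of $\bar L'$. A retract of a finitely presented group is finitely presented. □

## 7. Undecidability

This section proves Theorem 1.4. It is independent of §§2–6 and uses its own notation. Fix $n$, write $\Gamma=\Gamma_n$, and put
$$V=\langle t,u\mid tu\cdots t^nu^n=ut\cdots u^nt^n\rangle,\qquad B=\langle V,w\mid w^{-1}tw=u\rangle .$$
Then $\Gamma=\langle B,c\mid c^{-1}tc=w\rangle$. The abelianization of $V$ is free abelian with basis $t,u$.

LEMMA 7.1. *If $\chi:V\to\mathbb Z$ is a homomorphism with $\chi(t),\chi(u)>0$, then $\ker\chi$ is a nontrivial finitely generated free group.*

*Proof.* The two sides of the relation are positive words with different first letters and different last letters. So $\chi$ induces a Morse function on the corresponding infinite cyclic cover of the presentation complex, and every ascending or descending link is a single arc. By the Morse lemma [BB97, Lemma 2.5], the cover is homotopy equivalent to a level set, which is a finite graph. The kernel is nontrivial because $V$ is not cyclic. □

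Let $N$ be the kernel for $\chi(t)=\chi(u)=1$, so that $V=N\rtimes\langle t\rangle$.

LEMMA 7.2. *The group $\Gamma$ is the mapping torus of an automorphism of $N*\langle b\rangle*\langle c\rangle$. For $n=1$ the automorphism is the one stated in Theorem 1.4, and for $n\ge9$ the group $\Gamma$ is hyperbolic.*

*Proof.* Put $a=tut^{-2}\in N$ and $b=wt^{-1}$. The two HNN relations become $tbt^{-1}=ba$ and $tct^{-1}=cb$, which proves the first assertion. For $n=1$ we have $V=\mathbb Z^2$ and $N=\langle a\rangle$.

Let $R$ be the relator of $V$. It has length $2n(n+1)$. An ordered pair of consecutive syllables occurs at most once in the cyclic words $R$ and $R^{-1}$ taken together. So a piece has at most three syllables, and its length is at most $3n$. For $n\ge9$ this gives the condition $C'(1/6)$, so $V$ is hyperbolic.

An HNN-extension of a torsion-free hyperbolic group over two nonconjugate maximal cyclic subgroups is hyperbolic [BF92], [KM98], and it is torsion-free. The elements $t,u,w$ all map to $1$ under a homomorphism $B\to\mathbb Z$, so none is a proper power. Abelianization shows that $\langle t\rangle$ and $\langle u\rangle$ are not conjugate in $V$, and that $\langle t\rangle$ and $\langle w\rangle$ are not conjugate in $B$. Hence $B$ is hyperbolic, and then so is $\Gamma$. □

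*Definition* 7.3. Let $Q$ be a finite set. A permutation $\tau$ of $\mathbb Z\times Q$ is *piecewise affine* if $\mathbb Z\times Q$ is partitioned into finitely many progressions $(e_j+d_j\mathbb Z)\times\{q_j\}$, $j\in J$, on which
$$\tau(e_j+d_jk,\,q_j)=(e_j'+d_j'k,\,q_j')\qquad(k\in\mathbb Z).$$
Here $d_j$ and $d_j'$ are positive integers.

LEMMA 7.4. *There are a piecewise affine permutation $\tau$ of some $\mathbb Z\times Q$, an element $0\in Q$, and a point $x_0=(h,0)$ with $h>0$, such that:*

(1) *the orbit of $(k,0)$ is infinite for every $k>0$;*

(2) *the set $I=\{k>0:(k,0)\text{ lies in the orbit of }x_0\}$ is not recursive.*

*Proof.* *Step* 1 (An increasing map). Fix a deterministic counter machine whose halting set is not recursive [Min67]. We may assume that it has one halting state and that it empties its counters before halting. Assign distinct primes to its states and counters, and let $m$ be their product. Encode a configuration by the prime of its state, multiplied by each counter prime raised to the value of that counter. Let $h$ be the prime of the halting state.

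One step of the machine multiplies the code by a positive rational number whose denominator divides $m$. This multiplier depends only on which of the chosen primes divide the code. Define $\eta:\mathbb Z\to\mathbb Z$ by the same rule when exactly one state prime divides $k$ and that prime is not $h$. Put $\eta(k)=k$ otherwise.

Choose a prime $\ell>m$, and put $\theta(k)=\ell\,\eta(k)$. There are rational numbers $r_1,\dots,r_m>1$ with $\theta(k)=r_ik$ for $k\equiv i\pmod m$. Also $\theta^j(k)=\ell^j\eta^j(k)$.

Consider the graph on the positive integers in which $k$ is joined to $\theta(k)$. All its components are infinite, since $\theta(k)>k$. Two vertices lie in the same component if and only if they have a common forward iterate. Codes are prime to $\ell$, so the code of an initial configuration lies in the component of $h$ if and only if the machine halts from that configuration. Hence this component is not recursive.

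*Step* 2 (Walking around a component). Let $Q=\mathbb Z/(m+1)$. Let $\iota$ be the involution of $\mathbb Z\times Q$ that exchanges $(k,0)$ with $(\theta(k),i)$ whenever $1\le i\le m$ and $k\equiv i\pmod m$, and that fixes all other points. It is well defined because $\theta$ is injective on each residue class. Let $\tau$ be $\iota$ followed by $(k,i)\mapsto(k,i+1)$. Then $\tau$ is a piecewise affine permutation.

We claim that, for $k>0$, the forward orbit of $(k,1)$ passes through $(k,2),\dots,(k,m),(k,0)$. Let $1\le i\le m$. If $\iota$ fixes $(k,i)$, then $\tau(k,i)=(k,i+1)$. Otherwise $k=\theta(k')$ with $0<k'<k$ and $k'\equiv i \pmod m$, and $\tau(k,i)=(k',1)$. By induction on $k$, the orbit goes on to reach $(k',0)$, and $\tau(k',0)=(k,i+1)$. This proves the claim.

So $\{k\}\times Q$ lies in a single orbit, and that orbit also contains $\{\theta(k)\}\times Q$. Conversely, $\tau$ moves a positive first coordinate only along edges of the graph. Hence the orbit of $(k,0)$ is exactly the component of $k$ times $Q$. Both assertions now follow from Step 1. □

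Fix $\tau$ as in Lemma 7.4, and let $D$ be a common multiple of all the $d_j$ and $d_j'$.

LEMMA 7.5. *There is a right action of $B$ on $\Omega=(\mathbb Z\times Q)\sqcup(\mathbb Z\times J)$ such that:*

(1) *$w$ exchanges the two parts, and $w^2=\tau$ on $\mathbb Z\times Q$;*

(2) *$t$ acts on $\mathbb Z\times Q$ by adding $D$ to the first coordinate;*

(3) *the stabilizer $H$ of $x_0$ is a finitely generated free group.*

*Proof.* Let $V$ act on each copy of $\mathbb Z$ by translations. On $\mathbb Z\times Q$, both $t$ and $u$ add $D$. On $\mathbb Z\times\{j\}$, the element $t$ adds $D/d_j'$ and $u$ adds $D/d_j$. Let $w$ act by
$$(e_j+d_jk,\,q_j)\longmapsto(k,j)\longmapsto(e_j'+d_j'k,\,q_j').$$
This is a permutation of $\Omega$, and substitution shows that $xtw=xwu$ for all $x\in\Omega$. So we have an action of $B$ satisfying (1) and (2).

For (3), let $H$ act on the Bass–Serre tree of $B$. The $H$-orbits of vertices correspond to the $V$-orbits in $x_0B$, and the $H$-orbits of edges correspond to the $\langle t\rangle$-orbits in $x_0B$. There are finitely many of each. The edge stabilizers in $H$ are trivial, because $\langle t\rangle$ acts freely on $\Omega$. The vertex stabilizers are conjugates of kernels as in Lemma 7.1. Thus $H$ is a free product of finitely many finitely generated free groups. □

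*Proof of Theorem 1.4.* In view of Lemma 7.2, only (1) and (2) remain.

In $\Gamma$, the subgroups $B$ and $c^{-1}Vc$ generate their amalgam $E$ over $\langle w\rangle=c^{-1}\langle t\rangle c$. We have $c^{-1}Vc=N'\rtimes\langle w\rangle$, where $N'=c^{-1}Nc$. For $\gamma\in B$, the group $N_\gamma=\gamma N'\gamma^{-1}$ depends only on the coset $\gamma\langle w\rangle$, and
$$E=\Big(\mathop{\ast}_{\gamma\in B/\langle w\rangle}N_\gamma\Big)\rtimes B .$$
For an $H$-invariant subset $O\subset B/\langle w\rangle$, put
$$K_O=\Big(\mathop{\ast}_{\gamma\in O}N_\gamma\Big)\rtimes H .$$
A nontrivial element of $N_\gamma$ lies in $K_O$ if and only if $\gamma\langle w\rangle\in O$. If $H$ acts freely on $O$ with $i$ orbits, then $K_O$ is the free product of $H$ and $i$ copies of $N$. Note that $\gamma\langle w\rangle$ has trivial stabilizer in $H$ exactly when $x_0\gamma$ has infinite $\langle w\rangle$-orbit.

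Since $I$ is not recursive, there is $k_0>0$ such that
$$I_0=\{j\ge0:k_0+jD\in I\}$$
is not recursive. In particular $I_0$ is nonempty, so by Lemma 7.5 we have $(k_0,0)=x_0\gamma_0$ for some $\gamma_0\in B$. Put $\gamma_j=\gamma_0t^j$. Then $x_0\gamma_j=(k_0+jD,0)$. By Lemmas 7.4 and 7.5, the cosets $\langle w\rangle$ and $\gamma_j\langle w\rangle$ have trivial stabilizers in $H$, and
$$\gamma_j\in H\langle w\rangle\iff x_0\gamma_j\in x_0\langle w\rangle\iff j\in I_0 .$$

Let $K=\langle H,N'\rangle$. This is $K_O$ for the $H$-orbit $O$ of $\langle w\rangle$, so $K\cong H*N$ is finitely generated and free. Fix $1\ne z\in N'$. Then $\gamma_jz\gamma_j^{-1}\in K$ if and only if $j\in I_0$. This proves (1).

A finite generating set for $K_j=\langle K,\gamma_jN'\gamma_j^{-1}\rangle$ can be computed from $j$. We have $K_j\cong H*N$ if $j\in I_0$, and $K_j\cong H*N*N$ otherwise. These free groups have different ranks, so the rank of $K_j$ is not computable. A finite presentation of $K_j$ would yield its rank by abelianization. This proves (2). □
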